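\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\def\Tr{\mathop{\rm Tr}\nolimits}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\def\Opt{{\rm Opt}}
\def\N{{\cal N}}
\def\M{{\cal M}}
\def\cL{{\cal L}}
\def\E{{\cal E}}
\def\X{{\cal X}}
\def\cS{{\cal S}}
\def\T{{\cal T}}
\def\pa{{\rm par}}
\def\se{{\rm seq}}
\def\gn{{\rm gen}}
\def\tr{{\rm tr}}
\def\qed{\hfill$\Box$}
\title{Parallelizing Quantum Channel Tests with Linear Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We apply Convex Programming, in the spirit of the approach to statistical inference of Juditsky and Nemirovski, to testing two quantum channels. We ask how many parallel queries are needed to reproduce the error exponent per query of a given adaptive test with $n$ queries. The best known general bound is of order $n^2$, with a constant that depends on the channels. We prove that $O(n)$ queries suffice, with absolute constants, even when the given test uses its queries in an indefinite causal order. With $m$ parallel queries, the relative loss is $O(\sqrt{(n/m)\ln(m/n)})$, which is optimal up to the logarithm. The proof compares both tests with a convex-concave problem involving a single query.

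We give two further applications. Adaptive and parallel Stein exponents coincide for all channels on separable Hilbert spaces, without the finiteness assumption imposed in earlier work. For a constant type I error and an arbitrarily small type II error, the query complexity is determined up to an absolute constant factor, and is the same for all classes of tests.
\end{abstract}

\section{Introduction}
A black box applies one of two known quantum channels, $\N$ or $\M$, and we may query it $n$ times before deciding which. A {\sl parallel} test prepares one, possibly entangled, input for all queries and measures the outputs jointly. A {\sl sequential} (adaptive) test computes each input from the previous outputs and a quantum memory. A {\sl general} test may also use the queries in an indefinite causal order. Let $\E^\pa_n(\alpha)\le\E^\se_n(\alpha)\le\E^\gn_n(\alpha)$ be the largest values of $\ln(1/\beta)$ attainable in these classes, where $\beta$ is the type II error and the type I error is at most $\alpha$.

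Our subject is the price of giving up adaptivity. Bergh, Datta, Salzmann and Wilde \cite{BDSW} proved that for channels with finite max-relative entropy
\begin{equation}\label{old}
{\E^\pa_m(\alpha')\over m}\ \geq\ {(1-\alpha)\E^\se_n(\alpha)-\ln2\over n}-{Cn\over\sqrt m}\ln{8\over\alpha'},
\end{equation}
where $C$ depends on the channels. This bound requires $m\gg n^2$, and it leaves open whether the quadratic overhead is necessary. We show that it is not. For {\sl every} pair of channels and all $m\geq n$,
\begin{equation}\label{new}
{\E^\pa_m(\alpha')\over m}\ \geq\ {(1-\alpha-\eta)\E^\gn_n(\alpha)-\ln2\over n},\qquad
\eta=6\sqrt{{n\over m}\ln{30\over\alpha'}\ln{17m\over n}}.
\end{equation}
The loss $\eta$ involves neither the channels nor their dimensions, and it is small as soon as $m$ is a large constant multiple of $n$. The order of $\eta$ in $m/n$ is optimal up to the factor $\sqrt{\ln(m/n)}$.

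The comparison of adaptive and parallel tests has a long history. Adaptivity does not improve the error exponents of classical channels \cite{Hay}. For quantum channels it can help: two sequential queries may discriminate perfectly when no number of parallel ones does \cite{HHLW}, and the three classes of tests form a strict hierarchy \cite{BMQ}. Nevertheless, the sequential and parallel Stein exponents are equal in finite dimension \cite{WW,FFRS}. In infinite dimension, Bergh, Kochanowski, Salzmann and Datta \cite{BKSD} proved this equality under finiteness of a geometric R\'enyi divergence. The finite-dimensional strong converse was obtained recently in \cite{GJL,SS,WY,ZW}, with \cite{ZW} covering general tests, and Xu and Fang \cite{XF} made the underlying continuity property quantitative. These results on Stein exponents fix the pair of channels and let the number of queries grow. A second line of work studies the number of queries needed for prescribed errors \cite{NW,HMNW}. Its upper and lower bounds do not match for general quantum channels. Inequality (\ref{new}) is uniform over all pairs, and it has consequences for both lines of work.

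The proof shares its use of a saddle point problem with the work of Juditsky and Nemirovski \cite{JN}, see also \cite{JN09}, who deal with classical independent observations. They control exponential moments by a convex-concave function of a single observation and optimize the resulting Cram\'er-type bound. The minimax theorem then shows that the same optimal value bounds the best possible performance from the other side. No closed form for this value is needed. We build such a saddle point problem for one query to a channel. Its minimizer controls the exponential moments of every general test, and its maximizer certifies that a good parallel test exists.

Several tools are borrowed from elsewhere. Hybrid arguments based on overlaps of Stinespring dilations appear in \cite{YF,HMNW}. Complex interpolation was applied to R\'enyi divergences by Beigi \cite{Bei}, and to their channel versions in \cite{XF}. Lemma \ref{filter} below is due to Gour; we use it in the form given in \cite[Lemma 2]{WY}. The step that removes the quadratic overhead is a contour integration, which passes from $m$ queries back to one at the price of a small fraction of the exponent.

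Section \ref{sec:tests} defines the tests. Section \ref{sec:constr} presents the saddle point problem and the two bounds it yields. We derive (\ref{new}) and its infinite-dimensional version in Section \ref{sec:par}, and treat query complexity in Section \ref{sec:query}. The proofs of the propositions are given in the appendix.

\bigskip\noindent{\bf Notation.} Hilbert spaces are complex and, except in Section \ref{sec:inf}, finite-dimensional. We write $\|\cdot\|$ for the spectral norm of an operator and the Euclidean norm of a vector, and $\|\cdot\|_\tr$ for the trace norm. For a square matrix $G$, we set $\Re G={1\over2}(G+G^*)$ and $\Im G={1\over2i}(G-G^*)$. Relation $G\succeq H$ means that $G-H$ is positive semidefinite. A {\sl state} is a positive semidefinite operator of unit trace. If $X:A\to B\otimes E$ and $W$ acts on $E$, we abbreviate $(I_B\otimes W)X$ to $WX$.

\section{Tests with $n$ queries}\label{sec:tests}
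A {\sl channel} is a completely positive trace preserving map from operators on an input space $A$ to operators on an output space $B$. Every channel is of the form $\rho\mapsto\Tr_E(V\rho V^*)$ for an isometry $V:A\to B\otimes E$, called its {\sl dilation}. The Choi matrix of a linear map $\cL$ is $J(\cL)=\sum_{i,j}e_ie_j^*\otimes\cL(e_ie_j^*)$, where $\{e_i\}$ is a fixed orthonormal basis of $A$.

Following \cite{BMQ}, a {\sl general test with $n$ queries} is a pair of positive semidefinite operators $T_+,T_-$ on $(A\otimes B)^{\otimes n}$ such that
\begin{equation}\label{norm}
\Tr\big((T_++T_-)\,[J(\cL_1)\otimes\dots\otimes J(\cL_n)]\big)=1\quad\hbox{for all channels }\cL_1,\dots,\cL_n.
\end{equation}
When the box applies $\cL$, the test {\sl accepts} with probability $\Tr(T_+J(\cL)^{\otimes n})$. Every sequential test has such a representation, whatever the size of its memory \cite{CDP}. The parallel tests are exactly those with $T_++T_-=\rho\otimes I_{B^{\otimes n}}$ for a state $\rho$ on $A^{\otimes n}$.

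The type I error of a test is its probability of rejecting under $\N$. The type II error is its probability of accepting under $\M$. The exponents $\E_n^\pa(\alpha)$, $\E_n^\se(\alpha)$, $\E_n^\gn(\alpha)$ are as in the introduction and may equal $+\infty$. By compactness, the optimal parallel and general tests exist.

\section{Bounding error exponents by a saddle point problem}\label{sec:constr}
\subsection{Situation and goal}
We are given
\begin{itemize}
\item channels $\N$ and $\M$ with respective dilations $V,U:A\to B\otimes E$, the space $E$ being the same for both;
\item parameters $\theta\in(0,1)$ and $\delta\in(0,1/3]$.
\end{itemize}
We want a quantity, defined in terms of one query, that bounds $\E^\gn_n$ from above and $\E^\pa_m$ from below.

\subsection{The construction}
Equip the linear space $\X=\{WU:\ W\hbox{ is an operator on }E\}$ with two norms,
$$
|X|_0=\|X\|,\qquad |X|_1=\min\{\|W\|:\ X=WU\},
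$$
so that $|X|_0\le|X|_1$. Calder\'on's interpolation norm is
\begin{equation}\label{interp}
|X|_\theta=\inf_F\ \max_{j=0,1}\ \sup_{t\in{\bf R}}|F(j+it)|_j .
\end{equation}
Here $F$ runs through the bounded continuous $\X$-valued functions on the strip $0\le\Re z\le1$ that are analytic in its interior and satisfy $F(\theta)=X$. By the maximum principle, $\|X\|\le|X|_\theta$. We use one nontrivial fact about this norm, {\sl Calder\'on's duality theorem} \cite[Corollary 4.5.2]{BL}: the norm $|\cdot|_\theta^*$ dual to $|\cdot|_\theta$ is equal to the norm obtained by applying (\ref{interp}) to the dual norms $|\cdot|_0^*$ and $|\cdot|_1^*$.

Let
$$
\cS=\{\rho+\delta Z:\ \rho\hbox{ is a state on }A,\ \|Z\|_\tr\le1\},\qquad
\Phi(X;S)=\Re\Tr\big(S[I-V^*X]\big),
$$
and consider the convex optimization problem
\begin{equation}\label{primal}
\Opt(\theta,\delta)=\min_{|X|_\theta\le1}\max_{S\in\cS}\Phi(X;S)
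=\min_{|X|_\theta\le1}\Big\{\lambda_{\max}\big(\Re[I-V^*X]\big)+\delta\|I-V^*X\|\Big\}.
\end{equation}
The function $\Phi$ is affine in each argument, and both domains are convex and compact. By the minimax theorem,
\begin{equation}\label{dual}
\Opt(\theta,\delta)=\max_{S\in\cS}\big[\Re\Tr S-\nu(S)\big],\qquad
\nu(S)=\max_{|X|_\theta\le1}|\Tr(SV^*X)|.
\end{equation}
Note that $\nu$ is a seminorm with $\nu(S)\le\|S\|_\tr$, and that $0\le\Opt(\theta,\delta)\le1+\delta$.

The minimizer in (\ref{primal}) can be thought of as an exponential tilt of $V$ towards $U$. It limits the performance of all tests.

\begin{proposition}\label{prop:gen}
In the above situation, let $L=\delta/\theta$. Assume that a general test with $n$ queries accepts with probability at least $p$ under $\N$ and at most $e^{-L}$ under $\M$. Then
$$
(p-\delta)L\ \le\ {2n\over\theta}\,\Opt(\theta,\delta)+\ln2 .
$$
\end{proposition}
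For proof, see Appendix \ref{pf:gen}.

The maximizer in (\ref{dual}) shows that parallel tests nearly reach this limit.

\begin{proposition}\label{prop:par}
Let $m$ be a positive integer, let $\alpha\in(0,1)$ and $0\le b\le\Opt(\theta,\delta)$, and set $a=1+\ln(4+4mb)$. Then
$$
\E^\pa_m(\alpha)\ \ge\ {2\over\theta}\left[{mb\over(1+\delta)(1+3\delta a)}-\ln{30\over\alpha}\right].
$$
\end{proposition}
For proof, see Appendix \ref{pf:par}.

\paragraph{Discussion.} Both bounds have the Cram\'er form of \cite{JN}, with $2/\theta$ as the scale parameter. The set $\cS$ has to contain non-Hermitian matrices, because a test can compare two different inputs coherently. The parameter $\delta$ keeps these matrices close to states, and this is why the two bounds have nearly the same leading factor. Proposition \ref{prop:par} bounds the performance of the optimal parallel test, which solves a semidefinite program. It does not describe that test in closed form.

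\section{Application: parallelizing a test}\label{sec:par}
\subsection{The result}
Eliminating $\Opt$ between the two propositions gives our main result.

\begin{proposition}\label{prop:main}
Let $\N,\M$ be arbitrary channels, let $m\ge n\ge1$, $\alpha\in[0,1)$ and $\alpha'\in(0,1)$, and assume that
$$
\eta:=6\sqrt{{n\over m}\ln{30\over\alpha'}\ln{17m\over n}}\ <\ 1-\alpha.
$$
Then
\begin{equation}\label{main}
{\E^\pa_m(\alpha')\over m}\ \ge\ {(1-\alpha-\eta)\,\E^\gn_n(\alpha)-\ln2\over n}.
\end{equation}
\end{proposition}
For proof, see Appendix \ref{pf:main}.

\paragraph{Near-optimality.} Two examples with $\dim A=1$ and a classical output bit show how little room is left.

The overhead cannot be sublinear. Let $\N$ output 1 with probability $1/n$, and let $\M$ always output 0. Accepting when a 1 is seen gives $\E^\pa_n(1/2)=\infty$. With $m\le n/4$ queries, a 1 is seen with probability at most $1/4$. A test with type I error at most $1/2$ must then accept the all-zero outcome with probability at least $1/4$, so that $\E^\pa_m(1/2)\le\ln4$.

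The loss cannot be of smaller order than $\sqrt{n/m}$. Let $n=1$, and let $\N$ and $\M$ output 1 with probabilities $1/2$ and $e^{-L}\le1/2$, so that $\E^\gn_1(1/2)\ge L$. By the central limit theorem, there is $c>0$ such that for all large $m$ the number $N$ of ones is at most $m/2-c\sqrt m$ with $\N$-probability at least $1/3$. A test with type I error at most $1/4$ accepts on a part of this event of $\N$-probability at least $1/12$. The likelihood ratio of $\M$ to $\N$ is at least $e^{-LN}$, whence $\E^\pa_m(1/4)\le L(m/2-c\sqrt m)+\ln12$. Letting $L\to\infty$, we see that (\ref{main}) can hold for all channels only with $\eta\ge c/\sqrt m$.

We do not know whether the factor $\sqrt{\ln(17m/n)}$ in $\eta$ can be removed.

\subsection{Channels on infinite-dimensional spaces}\label{sec:inf}
Since (\ref{main}) contains no parameter of the channels, it survives a passage to the limit in the dimension. In this subsection the input, output and memory spaces are separable, and tests are defined operationally, as in the introduction.

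\begin{proposition}\label{prop:inf}
For arbitrary channels $\N,\M$ on separable Hilbert spaces, Proposition \ref{prop:main} holds with $\E^\se_n$ in place of $\E^\gn_n$. Consequently, the sequential and the parallel Stein exponents are equal:
$$
\lim_{\alpha\to+0}\ \limsup_{n\to\infty}{\E^\se_n(\alpha)\over n}
=\lim_{\alpha\to+0}\ \liminf_{m\to\infty}{\E^\pa_m(\alpha)\over m}\ \in[0,\infty].
$$
\end{proposition}
For proof, see Appendix \ref{pf:inf}. This removes the finiteness assumption under which the equality was established in \cite{BKSD}.

\section{Application: query complexity}\label{sec:query}
Let $n^\pa(\alpha,\beta)$ and $n^\gn(\alpha,\beta)$ be the least numbers of queries for which a parallel, respectively general, test has errors at most $\alpha$ and $\beta$. Exchanging the channels if necessary, we may assume that $\beta\le\alpha$.

\begin{proposition}\label{prop:query}
Let $0<\beta\le\alpha\le1/3$, and set
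$$
\Opt_\beta=\Opt\left({1\over100\ln(1/\beta)},\,{1\over100}\right).
$$
Then
\begin{equation}\label{query}
{1\over8000\,\Opt_\beta}\ \le\ n^\gn(\alpha,\beta)\ \le\ n^\pa(\alpha,\beta)\ \le\ {8\lceil\log_3(1/\alpha)\rceil\over\Opt_\beta}.
\end{equation}
In particular, $n^\pa(\alpha,\beta)\le O(1)\ln(1/\alpha)\,n^\gn(\alpha,\beta)$ with an absolute constant $O(1)$. The factor $\ln(1/\alpha)$ is of the right order: there are a pair of channels and a constant $c>0$ such that $n^\gn(\alpha,\beta)\le2$ and $n^\pa(\alpha,\beta)\ge c\ln(1/(4\alpha))$ for all $\beta\le\alpha$.
\end{proposition}
For proof, see Appendix \ref{pf:query}.

Thus the worst-case price of parallelism is governed by the {\sl larger} of the two errors. When $\alpha$ is fixed, (\ref{query}) determines the query complexity of all three classes up to a constant factor, however small $\beta$ is. We have not tried to optimize the constants.

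\paragraph{Illustration.} Let $\N,\M$ be unitary qubit channels with $V^*U={\rm Diag}\{e^{i\phi},e^{-i\phi}\}$, $0<\phi\le\pi/2$. We can take $\dim E=1$. Then $\X={\bf C}U$, and all the norms $|\cdot|_\theta$ coincide. It follows that $\delta\sin\phi\le\Opt(\theta,\delta)\le\delta\phi+\phi^2/2$, and (\ref{query}) recovers the familiar fact that the complexity is of order $1/\phi$ for every $\beta$.

\appendix
\section{Proofs}
For $X:A\to B\otimes E$, let ${\rm vec}(X)=\sum_ie_i\otimes Xe_i$. Then $\Tr_E({\rm vec}(X){\rm vec}(Y)^*)$ is the Choi matrix of the map $\rho\mapsto\Tr_E(X\rho Y^*)$. Given a general test $(T_+,T_-)$ with $n$ queries, we define the multilinear maps
$$
\Psi_\pm(X_1,\dots,X_n)=(T_\pm^{1/2}\otimes I_{E^{\otimes n}})\,[{\rm vec}(X_1)\otimes\dots\otimes{\rm vec}(X_n)],\qquad\Psi=(\Psi_+,\Psi_-),
$$
and abbreviate $\Psi(X,\dots,X)$ to $\Psi(X)$. If $X$ is a dilation of a channel, then $\Psi(X)$ is a unit vector, and $\|\Psi_+(X)\|^2$ is the acceptance probability under this channel.

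\begin{lemma}\label{amp}
{\rm(i)} $\|\Psi(X_1,\dots,X_n)\|\le\prod_k\|X_k\|$.

{\rm(ii)} If $Y^*X=I$, then $\langle\Psi(Y),\Psi(X)\rangle=1$.

{\rm(iii)} $\|\Psi_\pm(X)\|\le|X|_1^n\,\|\Psi_\pm(U)\|$ for all $X\in\X$.
\end{lemma}
{\bf Proof.} (i) Let $\|X_k\|\le1$ for all $k$. The map $\rho\mapsto\Tr_E(X_k\rho X_k^*)$ becomes a channel after adding the completely positive map $\rho\mapsto\Tr([I-X_k^*X_k]\rho)\,\sigma_0$, with $\sigma_0$ a fixed state. Hence $\|\Psi(X_1,\dots,X_n)\|^2\le1$ by (\ref{norm}). The general case follows by homogeneity.

(ii) The inner product is the left hand side of (\ref{norm}) with all $\cL_k$ equal to the trace preserving map $\rho\mapsto\Tr_E(X\rho Y^*)$. The Choi matrix of this map is $J_0+H_1+iH_2$, where $J_0=I/\dim B$ and the $H_j$ are Hermitian with $\Tr_BH_j=0$. For small $t>0$, the matrices $J_0$ and $J_0+tH_j$ are Choi matrices of channels. Our map is therefore a combination of channels with complex coefficients summing to 1. By multilinearity, (\ref{norm}) extends to such combinations.

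(iii) The operator $W^{\otimes n}$ acts on $E^{\otimes n}$, so that $\Psi_\pm(WU)=W^{\otimes n}\Psi_\pm(U)$. \qed

\subsection{Proof of Proposition \ref{prop:gen}}\label{pf:gen}
Let $X$ be an optimal solution to (\ref{primal}), and set
$$
\lambda=\lambda_{\max}\big(\Re[I-V^*X]\big),\qquad g=\|I-V^*X\|,
$$
so that $\Opt:=\Opt(\theta,\delta)=\lambda+\delta g$. Since $\|X\|\le1$, we have $0\le\lambda\le g$. If $n\,\Opt>\delta/2$, then $2n\,\Opt/\theta>L$ and there is nothing to prove. We thus assume that $x:=n\lambda\le\delta/2$.

\medskip\noindent{\bf 1$^0$.} We first bound an exponential moment. Let $h_+=L-\ln2$ and $h_-=-\ln2$. Since $\|\Psi_+(U)\|^2\le e^{-L}$,
\begin{equation}\label{det}
e^{h_+}\|\Psi_+(U)\|^2+e^{h_-}\|\Psi_-(U)\|^2\le1.
\end{equation}
Given $\epsilon>0$, take $F$ as in (\ref{interp}) with $F(\theta)=X$ and $|F(j+it)|_j\le1+\epsilon$. The function
$$
z\mapsto\big(e^{zh_+/2}\Psi_+(F(z)),\ e^{zh_-/2}\Psi_-(F(z))\big)
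$$
is bounded and continuous in the strip and analytic in its interior. Its norm is at most $(1+\epsilon)^n$ on the line $\Re z=0$ by Lemma \ref{amp}.(i). The same bound holds on $\Re z=1$ by Lemma \ref{amp}.(iii) and (\ref{det}). Applying the maximum principle at $z=\theta$ and letting $\epsilon\to0$, we get
\begin{equation}\label{tilt}
e^{\theta h_+}\|\Psi_+(X)\|^2+e^{\theta h_-}\|\Psi_-(X)\|^2\le1.
\end{equation}

\medskip\noindent{\bf 2$^0$.} Next we compare $X$ with an isometry. Let $V^*X=OP$ be a polar decomposition, with $O$ unitary and $P\succeq0$. We have $\|V^*X\|\le1$ and $\Re(V^*X)\succeq(1-\lambda)I$. All singular values of $V^*X$ therefore lie in $[1-\lambda,1]$, whence
$$
\|I-P\|\le\lambda,\qquad\|O-I\|\le\|O-OP\|+\|OP-I\|\le\lambda+g\le2g.
$$
Put $\widetilde V=VO$ and $\widetilde X=X+\widetilde V(I-P)$. Then $\widetilde V$ is an isometry, $\widetilde V^*\widetilde X=I$, and $\|\widetilde X-X\|\le\lambda$. By Lemma \ref{amp}.(ii), $\langle\Psi(\widetilde V),\Psi(\widetilde X)\rangle=1$. Replacing $X$ with $\widetilde X$ in one argument at a time, we obtain from Lemma \ref{amp}.(i) that
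$$
\|\Psi(\widetilde X)-\Psi(X)\|\le\sum_{k=0}^{n-1}\lambda(1+\lambda)^k\le e^x-1\le x+x^2.
$$
As $x\le\delta/2$, it follows that
\begin{equation}\label{overlap}
|\langle\Psi(\widetilde V),\Psi(X)\rangle|^2\ge(1-x-x^2)^2\ge1-2x-\delta^2/2.
\end{equation}
In the same way, $\|\Psi(\widetilde V)-\Psi(V)\|\le n\|O-I\|\le2ng$. For unit vectors $v,w$ and an orthogonal projector $\Pi$ one has $\big|\|\Pi v\|^2-\|\Pi w\|^2\big|\le\|v-w\|$. Consequently,
\begin{equation}\label{ptilde}
\widetilde p:=\|\Psi_+(\widetilde V)\|^2\ge p-2ng.
\end{equation}

\medskip\noindent{\bf 3$^0$.} By the Cauchy--Schwarz inequality, (\ref{tilt}) and $\theta L=\delta$,
$$
|\langle\Psi(\widetilde V),\Psi(X)\rangle|^2\le\widetilde p\,e^{-\theta h_+}+(1-\widetilde p)e^{-\theta h_-}=2^\theta\big[1-\widetilde p\,(1-e^{-\delta})\big].
$$
Together with (\ref{overlap}) and $2^{-\theta}\ge1-\theta\ln2$, this gives
$$
\widetilde p\,(1-e^{-\delta})\le\theta\ln2+2x+\delta^2/2.
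$$
By (\ref{ptilde}) and $\delta-\delta^2/2\le1-e^{-\delta}\le\delta$, the left hand side is at least $p\delta-\delta^2/2-2ng\delta$. Thus
$$
(p-\delta)\delta\le2n(\lambda+\delta g)+\theta\ln2=2n\,\Opt+\theta\ln2,
$$
and it remains to divide by $\theta$. \qed

\subsection{Proof of Proposition \ref{prop:par}}\label{pf:par}
We may assume that $\E:=\E^\pa_m(\alpha)$ is finite. Let $\beta=e^{-\E}$.

\medskip\noindent{\bf 1$^0$.} We start with Gour's lemma, and include its short proof.

\begin{lemma}\label{filter}
There is an operator $W$ on $E^{\otimes m}$ with $\|W\|\le\beta^{-1/2}$ such that $Y=WU^{\otimes m}$ satisfies $\|V^{\otimes m}-Y\|\le\sqrt{1-\alpha}$.
\end{lemma}
{\bf Proof.} Let a parallel test accept with probability $p$ under $\N$ and $q$ under $\M$. Either $p<1-\alpha$ or $q\ge\beta$, and in both cases $p-q/\beta\le1-\alpha$. Writing $\Gamma=J(\N)^{\otimes m}-\beta^{-1}J(\M)^{\otimes m}$, we get by semidefinite duality
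$$
\min\big\{\|\Tr_{B^{\otimes m}}K\|:\ K\succeq0,\ K\succeq\Gamma\big\}
=\max\big\{\Tr(T\Gamma):\ 0\preceq T\preceq\rho\otimes I,\ \rho\hbox{ a state}\big\}\le1-\alpha.
$$
Let $K$ be a minimizer. For $X:A^{\otimes m}\to B^{\otimes m}\otimes E^{\otimes m}$, let $[X]$ be ${\rm vec}(X)$ arranged as a matrix with columns indexed by a basis of $E^{\otimes m}$. Then $[WX]=[X]W^T$ and $\|X\|^2=\|\Tr_{B^{\otimes m}}[X][X]^*\|$. The relation $K\succeq\Gamma$ reads
$$
[V^{\otimes m}][V^{\otimes m}]^*\preceq\beta^{-1}[U^{\otimes m}][U^{\otimes m}]^*+K.
$$
Recall that $MM^*\preceq NN^*$ implies $M=NC$ with $\|C\|\le1$. Hence
$$
[V^{\otimes m}]=\beta^{-1/2}[U^{\otimes m}]C_1+K^{1/2}C_2
$$
for some contractions $C_1,C_2$. With $W=\beta^{-1/2}C_1^T$ we have $[V^{\otimes m}-Y][V^{\otimes m}-Y]^*\preceq K$, and the claim follows. \qed

\medskip\noindent{\bf 2$^0$.} The operator $Y$ belongs to $\X^{\otimes m}$. It thus defines a homogeneous polynomial $f(\ell)=\ell^{\otimes m}(Y)$ of degree $m$ on the space of linear forms $\ell$ on $\X$. We bound $f$ in both dual norms.

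By the Hahn--Banach theorem, $\ell(X)=\Tr(M_0X)$ with $\|M_0\|_\tr=|\ell|_0^*$. Since $\|Y\|\le2$,
$$
|f(\ell)|=|\Tr(M_0^{\otimes m}Y)|\le2(|\ell|_0^*)^m.
$$
Next, there is an operator $M_1$ on $E$ such that $\ell(W'U)=\Tr(M_1W')$ for all $W'$, and $\|M_1\|_\tr=|\ell|_1^*$. Therefore
$$
|f(\ell)|=|\Tr(M_1^{\otimes m}W)|\le\beta^{-1/2}(|\ell|_1^*)^m.
$$
By the duality theorem, $\ell$ is the value at $\theta$ of an analytic family of linear forms whose boundary norms exceed $|\ell|_\theta^*$ by an arbitrarily small amount. Composing $f$ with this family and applying the three lines theorem, we get $|f(\ell)|\le2e^{\theta\E/2}(|\ell|_\theta^*)^m$.

Now take $\ell(X)=\Tr(SV^*X)$, so that $|\ell|_\theta^*=\nu(S)$. We conclude that the polynomial $\varphi(S)=\Tr\big(S^{\otimes m}(V^{\otimes m})^*Y\big)$ satisfies
\begin{equation}\label{upper}
|\varphi(S)|\le2e^{\theta\E/2}\,\nu(S)^m\quad\hbox{for all operators $S$ on $A$}.
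\end{equation}
On the other hand, $\|I-(V^{\otimes m})^*Y\|\le\sqrt{1-\alpha}\le1-\alpha/2$, whence
\begin{equation}\label{lower}
\Re\varphi(\sigma)\ge\alpha/2\quad\hbox{for all states $\sigma$ on $A$}.
\end{equation}

\medskip\noindent{\bf 3$^0$.} We now construct a segment of states such that $\nu$ decreases when we move off the segment in the imaginary direction. Let $S_*=\rho+\delta Z$ be an optimal solution to (\ref{dual}), and set $S=S_*/\Tr S_*$. Since $1-\delta\le|\Tr S_*|\le1+\delta$ and $\nu(S_*)\le|\Tr S_*|-b$, we have
$$
\nu(S)\le1-{b\over1+\delta}.
$$
The matrix $\Delta=S-\rho=\delta(Z-\rho\Tr Z)/\Tr S_*$ has zero trace, and $\|\Delta\|_\tr\le2\delta/(1-\delta)\le3\delta$. Let $\Delta=\sum_ks_ku_kv_k^*$ be its singular value decomposition, and let $D={1\over2}\sum_ks_k(u_ku_k^*+v_kv_k^*)$. Then
\begin{equation}\label{dom}
\Tr D\le3\delta,\qquad\Re(w\Delta)\preceq|w|D\quad\hbox{for all }w\in{\bf C}.
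\end{equation}
Set
$$
r=a-1=\ln(4+4mb),\qquad c=1+a\Tr D,\qquad\sigma(z)=c^{-1}\big[\rho+aD+z\Im\Delta\big].
$$
Let $z=x+iy$ belong to the rectangle $Q=\{|x|\le r,\ 0\le y\le1\}$, so that $|z|\le a$. Then
$$
c\,\sigma(z)=yS+R,\qquad R=(1-y)\rho+aD-\Re\big((y+ix)\Delta\big).
$$
By (\ref{dom}), $R\succeq0$, and $\Tr R=c-y$. In particular, $\sigma(x)$ is a state for real $x\in[-r,r]$. Furthermore, $\nu(R)\le\Tr R$, so that everywhere on $Q$
\begin{equation}\label{decay}
\nu(\sigma(z))\le{y\,\nu(S)+c-y\over c}\le1-yb'\le e^{-yb'},\qquad b':={b\over(1+\delta)(1+3\delta a)}.
\end{equation}

\medskip\noindent{\bf 4$^0$.} We integrate the entire function $\psi(z)=e^{-\cosh z}\varphi(\sigma(z))$ over the boundary of $Q$. Since $r>1$, (\ref{lower}) shows that the integral over the bottom side satisfies
$$
\Re\int_{-r}^r\psi(x)\,dx\ge{\alpha\over2}\cdot2e^{-\cosh1}\ge{\alpha\over5}.
$$
On $Q$ we have $|e^{-\cosh z}|=e^{-\cosh x\cos y}\le e^{-{1\over2}\cosh x}$. Thus, by (\ref{upper}) and (\ref{decay}),
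$$
|\psi(x+iy)|\le2\exp\{\theta\E/2-mb'y-{\textstyle{1\over2}}\cosh x\}.
$$
Let $\kappa=2\exp\{\theta\E/2-mb'\}$. The top side contributes at most
$$
\kappa\int_{\bf R}e^{-1/2-x^2/4}dx\le2.2\,\kappa.
$$
On the two vertical sides, ${1\over2}\cosh r\ge e^r/4=1+mb\ge1+mb'$, so that together they contribute at most $2\kappa/e\le0.8\,\kappa$. By Cauchy's theorem, $\alpha/5\le3\kappa$, that is,
$$
\theta\E/2\ge mb'-\ln(30/\alpha).
$$
This is the required inequality. \qed

\subsection{Proof of Proposition \ref{prop:main}}\label{pf:main}
Let $p=1-\alpha$, $k=m/n$, $l_1=\ln(30/\alpha')$ and $l_2=\ln(17k)$, so that $\eta=6\sqrt{l_1l_2/k}$ and $l_2>2$. It suffices to prove that
$$
\E^\pa_m(\alpha')\ge k\,[(p-\eta)L-\ln2]
$$
for every finite $L\le\E^\gn_n(\alpha)$ for which the right hand side is positive. For such an $L$ we have $L>\ln2$. We choose
$$
\delta=\sqrt{l_1\over2kl_2}={\eta\over6\sqrt2\,l_2}<{1\over16},\qquad\theta={\delta\over L}<1.
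$$
By Proposition \ref{prop:gen},
$$
\Opt(\theta,\delta)\ge b:={\theta\over2n}\big[(p-\delta)L-\ln2\big],
$$
and $b>0$ because $\delta<\eta$. Next, $mb\le k\delta/2\le k/2$, so the quantity $a$ in Proposition \ref{prop:par} satisfies $a\le\ln(6ek)\le l_2$. We also have $2mb/\theta=k[(p-\delta)L-\ln2]\le kL$. Proposition \ref{prop:par} now yields
\begin{eqnarray*}
\E^\pa_m(\alpha')&\ge&{2mb\over\theta}\,(1-\delta-3\delta l_2)-{2Ll_1\over\delta}\\
&\ge&k\left[\Big(p-2\delta-3\delta l_2-{2l_1\over k\delta}\Big)L-\ln2\right].
\end{eqnarray*}
Finally,
$$
2\delta+3\delta l_2+{2l_1\over k\delta}\le4\delta l_2+{2l_1\over k\delta}=4\sqrt2\,\sqrt{l_1l_2/k}\le\eta.\eqno{\Box}
$$

\subsection{Proof of Proposition \ref{prop:inf}}\label{pf:inf}
{\bf 1$^0$.} On each of the spaces $A$ and $B$, choose orthogonal projectors $\Pi_j$ of finite rank that increase strongly to the identity, and a state $\sigma_0$ supported on the range of $\Pi_1$. Define the channels
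$$
\T_j(\sigma)=\Pi_j\sigma\Pi_j+\Tr([I-\Pi_j]\sigma)\,\sigma_0.
$$
For every state $\sigma$ of the system together with a memory, $(\T_j\otimes{\rm id})(\sigma)\to\sigma$ in trace norm. Let $\N_j$ and $\M_j$ be the restrictions of $\T_j\circ\N$ and $\T_j\circ\M$ to inputs supported on the range of $\Pi_j$. These channels are finite-dimensional, and every parallel test for $(\N_j,\M_j)$ induces a parallel test for $(\N,\M)$ with the same errors.

Take a sequential test for $(\N,\M)$ with $n$ queries, type I error at most $\alpha$, and type II error $\beta$. Inserting $\T_j$ before and after each query produces a sequential test for $(\N_j,\M_j)$. Channels do not increase the trace distance, so we can make the $2n$ insertions one at a time and conclude that the errors of the new test converge to those of the original one. Hence, for any $\bar\alpha>\alpha$ and any finite $L<\ln(1/\beta)$, the pair $(\N_j,\M_j)$ has $\E^\gn_n(\bar\alpha)\ge L$ when $j$ is large. Apply Proposition \ref{prop:main} to this pair, let $\bar\alpha\downarrow\alpha$ and $L\uparrow\ln(1/\beta)$, and take the supremum over tests. This proves the first claim.

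\medskip\noindent{\bf 2$^0$.} For fixed $n$ and $\alpha'$, we have $\eta\to0$ as $m\to\infty$. Letting first $m$ and then $n$ tend to infinity, we get
$$
\liminf_{m\to\infty}{\E^\pa_m(\alpha')\over m}\ge(1-\alpha)\limsup_{n\to\infty}{\E^\se_n(\alpha)\over n}\quad\hbox{for all }\alpha,\alpha'\in(0,1).
$$
The exponents are monotone in the type I error, so we can let $\alpha,\alpha'\to+0$. The opposite inequality holds because parallel tests are sequential. \qed

\subsection{Proof of Proposition \ref{prop:query}}\label{pf:query}
Let $L=\ln(1/\beta)\ge\ln3$, $\delta=0.01$ and $\theta=\delta/L$.

\medskip\noindent{\bf 1$^0$.} Suppose that a general test with $n$ queries has errors at most $\alpha$ and $\beta$. By Proposition \ref{prop:gen} with $p=2/3$,
$$
n\,\Opt_\beta\ge{\delta\over2}\left[{2\over3}-0.01-{\ln2\over\ln3}\right]\ge{1\over8000}.
$$
This proves the first inequality in (\ref{query}). It also shows that all terms in (\ref{query}) are infinite when $\Opt_\beta=0$. The second inequality is evident.

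\medskip\noindent{\bf 2$^0$.} Let $\Opt_\beta>0$ and $m=\lceil6/\Opt_\beta\rceil$. Since $\Opt_\beta\le1.01$, we have $m\le8/\Opt_\beta$. Proposition \ref{prop:par} with $b=6/m$ and $a=1+\ln28$ gives
$$
\E^\pa_m(1/3)\ge200L\left[{6\over1.01\,(1+0.03a)}-\ln90\right]\ge2L.
$$
Run the corresponding test on $t=\lceil\log_3(1/\alpha)\rceil$ independent groups of $m$ queries, and accept if at least one run accepts. The resulting test is parallel. Its type I error is at most $3^{-t}\le\alpha$. Its type II error is at most $t\beta^2\le\beta$, because $t\le1/\alpha\le1/\beta$. This proves the third inequality.

\medskip\noindent{\bf 3$^0$.} Harrow, Hassidim, Leung and Watrous \cite{HHLW} constructed two channels, with Kraus operators $\{K_j\}$ and $\{K'_k\}$, that have the following properties: two sequential queries distinguish them without error, and the linear span of the products $K_j^*K'_k$ contains a positive definite matrix. This span is the set of all matrices $V^*WU$. Hence $V^*WU\succeq\gamma I$ for some contraction $W$ and some $\gamma\in(0,1)$.

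Consider a parallel test with $m$ queries, $T_++T_-=\rho\otimes I$, and errors at most $\alpha$ and $\beta\le\alpha$. By the Cauchy--Schwarz inequality and Lemma \ref{amp}.(iii),
$$
\gamma^m\le\Tr\big(\rho^T(V^*WU)^{\otimes m}\big)=\langle\Psi(V),\Psi(WU)\rangle\le\sqrt\beta+\sqrt\alpha\le2\sqrt\alpha.
$$
Thus $m\ge c\ln(1/(4\alpha))$ with $c=1/(2\ln(1/\gamma))$. \qed

\end{document}
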